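\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Qb}{{\bar{\Q}}}
\newcommand{\Qpb}{{\bar{\Q}_p}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\cris}{{\mathrm{cris}}}
\newcommand{\rig}{{\mathrm{rig}}}
\newcommand{\der}{{\mathrm{der}}}
\newcommand{\Mot}{\mathbf{Mot}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
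\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{conj}{Weak $p$-adic period conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rque}[Thm]{Remarks}
\newtheorem{rque}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The weak $p$-adic period conjecture]{The weak $p$-adic period conjecture for products of elliptic curves and Fermat varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak $p$-adic period conjecture of Ancona and Fr\u{a}\c{t}il\u{a} for products of elliptic curves, modular curves and Fermat hypersurfaces, in every codimension and at every place of good reduction. Beyond products of elliptic curves, the proof uses the recently announced Hodge theorem for CM abelian varieties. We deduce a converse to the Gross--Koblitz algebraicity theorem for the $p$-adic gamma function.
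\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety over $\Qb$, with good reduction $X_\F$ at a place above $p$. The crystalline cohomology of $X_\F$ contains two countable subspaces of very different origin:
\begin{itemize}
\item the classes of algebraic cycles on $X_\F$, with rational coefficients;
\item the algebraic de Rham cohomology $H^*_\dR(X/\Qb)$.
\end{itemize}
The class of a cycle on $X$ lies in both. The \emph{weak $p$-adic period conjecture} predicts that the intersection contains nothing else. It was raised by Ancona and Fr\u{a}\c{t}il\u{a} in \cite[\S 3]{AF}, and extends a conjecture of Andr\'e on abelian varieties with supersingular reduction. We recall it in \S\ref{s1}.

This is a transcendence statement: a class which does not lift should have a transcendental coordinate in an algebraic de Rham basis. Already the case of endomorphisms of abelian varieties is posed as a question in \cite[\S 3]{AF}, where the evidence includes an irrationality result for certain elliptic curves over quadratic fields. The complex counterpart is the de Rham--Betti conjecture, proven for products of elliptic curves by Kahn \cite{kahn} and by Kreutz, Shen and Vial \cite{KSV}. Both proofs start from W\"ustholz's theorem on complex periods \cite{wust}.

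Call an abelian variety over $\Qb$ with good reduction \emph{admissible} if each of its simple factors $A$ is of one of the following types.
\begin{itemize}
\item[(CM)] $A$ has complex multiplication by an abelian extension of $\Q$.
\item[(RM)] $\End^0(A)$ is a totally real field of degree $\dim A$.
\item[(QM)] $\End^0(A)$ is a totally indefinite quaternion algebra over a totally real field of degree $\frac12\dim A$.
\item[(S)] $A$ is a surface, $\End^0(A)=\Q$, and $A_\F$ is not supersingular.
\end{itemize}

\begin{Thm}\label{t1}
The weak $p$-adic period conjecture holds for every product of admissible abelian varieties, modular curves and Fermat hypersurfaces with good reduction. In particular, it holds for every product of elliptic curves with good reduction.
\end{Thm}

For Fermat varieties, the coordinates in question are monomials in values of Morita's $p$-adic gamma function $\Gamma_p$. Write $\langle x\rangle$ for the fractional part of $x\in\Q$.

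\begin{Cor}\label{c2}
Let $p$ be odd, let $m\ge3$ be prime to $p$, and let $n_1,\dots,n_{m-1}\in\Z$. For $t\in(\Z/m)^\times$, put
\[
\gamma(t)=\prod_{a=1}^{m-1}\Gamma_p\big(\langle ta/m\rangle\big)^{n_a},\qquad
w(t)=\sum_{a=1}^{m-1}n_a\Big(\langle ta/m\rangle-\frac12\Big).
\]
Then all the numbers $\gamma(t)$ are algebraic if and only if $w(pt)=w(t)$ for all $t$.
\end{Cor}

The ``if'' part goes back to Gross--Koblitz \cite{GK} and Koblitz--Ogus \cite{KO}. The new statement is the converse.

\begin{Rque}\label{r3}
a) The proof uses the Hodge conjecture for CM abelian varieties, which is the main theorem of the recent preprint \cite{openai} (see Theorem \ref{t.hodge}). This input is needed neither for products of elliptic curves (Remark \ref{r.ell}) nor for Theorem \ref{t.one}.

b) In \cite{AF} the period conjectures are put forward under a ramification condition at $p$, following \cite[I.5.3]{andre}. No such condition enters our proofs. Remark \ref{r.ram} spells out what this means for the Fermat cubic at $p=3$.

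c) We do not settle the conjecture for all abelian varieties. Among the cases left open are the powers of a surface with $\End^0(A)=\Q$ and supersingular reduction, and general CM abelian varieties (see Remark \ref{r.simple}).
\end{Rque}

\subsection*{Outline of the proof}
The conjecture says that a certain realisation functor is full. We compute the Tannakian group $H$ of its image in three steps.

A) We treat degree $1$ for \emph{all} abelian varieties (Theorem \ref{t.one}); this answers the question of \cite{AF} on endomorphisms. A de Rham class which vanishes on an abelian subvariety $Z$ of the special fibre has a primitive on the tube of $Z$. The normal bundle of $Z$ is trivial, so line bundles have few sections near $Z$, and the box principle gives a very small auxiliary function. Counting sections along a subvariety in this way is an idea of Hartshorne \cite{hart}, used in diophantine geometry by Bost \cite{bost}. The contradiction comes from Philippon's zero estimate \cite{phil}.

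B) We determine the abelian part of $H$. Step A) only detects characters which are differences of two CM types, that is, odd functions on a Galois group with values in $\{0,\pm1\}$. The characters of the cohomology of a Fermat variety take arbitrarily large values. However, those which are trivial on $H$ form a Galois module, and for an abelian Galois group the $\Q$-span of any nonzero such module contains a function of the first kind (Lemma \ref{l.small}).

C) We determine the derived group of $H$ by Goursat's lemma, as in Ribet \cite{ribet}. The scheme which combines this lemma with fullness in degree $1$ and connectedness is the one used in \cite{kahn}. Our proof of connectedness adapts an argument of Andr\'e given there.

\subsection*{Notation}
We fix embeddings $\Qb\subset\Qpb$ and $\Qb\subset\C$, and write $\F$ for the residue field of $\Qpb$. A smooth projective $\Qb$-variety $X$ \emph{has good reduction} if it is given with a smooth projective model over the valuation ring of $\Qb$; its special fibre is $X_\F$. Cycles have rational coefficients, and $\End^0=\End\otimes\Q$. Categories of motives carry the commutativity constraint modified by the usual signs.

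\section{Review of the conjecture}\label{s1}

Let $H^*_\cris$ be crystalline cohomology over $\F$ with coefficients in $\Qpb$, obtained from models over finite fields as in \cite[\S 2]{AF}. If $X$ has good reduction, Berthelot and Ogus \cite{BO} give an isomorphism
\begin{equation}\label{e.BO}
H^*_\dR(X/\Qb)\otimes_\Qb\Qpb\simeq H^*_\cris(X_\F).
\end{equation}
It is functorial and multiplicative, and it sends the class of a cycle to the class of its specialisation \cite[App. B]{GM}.

\begin{conj}[{\cite[\S 3]{AF}}]
If the class of a cycle on $X_\F$ lies in $H^*_\dR(X/\Qb)$, then it is the class of a cycle on $X$.
\end{conj}

We shall use the standard rigid analytic description of \eqref{e.BO}; see \cite[\S 1]{berth} and \cite{ogus}. Let $K/\Q_p$ be finite with residue field $\kappa$. For a smooth proper $\kappa$-variety, rigid cohomology over $K$ is functorially isomorphic to crystalline cohomology tensored with $K$. If $X$ has a smooth projective model over $\sO_K$ and $Z$ is a smooth closed subvariety of its special fibre, then $H^*_\rig(Z/K)$ is the de Rham cohomology of the tube $]Z[\ \subset X_K^{\mathrm{an}}$. Through \eqref{e.BO}, restriction to $Z$ becomes the restriction map
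\begin{equation}\label{e.tube}
H^*_\dR(X_K)\to H^*_\dR(\,]Z[\,).
\end{equation}

\section{Background}\label{s2}

\begin{thm}\label{t.hodge}
a) \cite[Th. 1.1]{openai} On a complex abelian variety of CM type, every Hodge class is algebraic.

b) \cite[Th. 7.1]{milne2} As a consequence of a), let $Y$ be an abelian variety over $\F$ and let $\ell\ne p$. Then $\ell$-adic homological equivalence on $Y$ is numerical equivalence, and the classes of $H^{2r}(Y,\Q_\ell(r))$ fixed by a power of Frobenius are spanned by algebraic classes.
\end{thm}

\begin{lemma}\label{l.cris}
The statements of Theorem \ref{t.hodge} b) also hold for $H^*_\cris$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_\mu$ be a basis of the cycles of codimension $r$ on $Y$ modulo numerical equivalence. Let $\F_q$ be any finite field over which $Y$ and the $z_i$ are defined. Frobenius acts semi-simply on $H^{2r}(Y,\Q_\ell)$, so its eigenvalue $q^r$ has multiplicity $\mu$. By \cite{KM}, the same is true on $H^{2r}_\cris(Y)$. The classes of the $z_i$ lie in this eigenspace, and pairing with a dual basis of cycles shows that they are linearly independent. They therefore form a basis of it.

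Since $q$ may be replaced by any of its powers, this proves the second statement. For the first, expand the class of a numerically trivial cycle in this basis and pair it with the dual basis.
\end{proof}

Let $\sM$ be the category of numerical motives over $\F$ generated by abelian varieties. It is a semi-simple Tannakian category over $\Q$ \cite{jannsen}, and $H_\cris$ is a fibre functor on it by Lemma \ref{l.cris}. For $M\in\sM$, let $P_M\subset\GL(H_\cris(M))$ be its Tannakian group. Being reductive, $P_M$ is the group fixing finitely many algebraic tensors \cite[I, 3.1]{900}. Hence it contains a power of the Frobenius of a model of $M$. By Lemma \ref{l.cris}, if $P_M$ is finite then $M$ is a sum of copies of $\un$.

Let $\sB$ be the category of pairs $N=(M,\Lambda)$, where $M\in\sM$ and $\Lambda$ is a $\Qb$-form of $H_\cris(M)$. Morphisms are the morphisms of $\sM$ which respect the forms. Kernels, cokernels, tensor products and duals are computed componentwise. Thus $\sB$ is Tannakian over $\Q$, with a fibre functor $\omega(N)=\Lambda$ over $\Qb$. Write $\langle N\rangle$ for the Tannakian subcategory generated by $N$, and $H_N\subset\GL(\Lambda)$ for its group. Forgetting $\Lambda$ gives an inclusion
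\begin{equation}\label{e.PH}
P_M\subset H_N\otimes_\Qb\Qpb .
\end{equation}

The category $\langle N\rangle$ need not be neutral, but its extension of scalars $\langle N\rangle_\Qb$ is the category of representations of $H_N$; see \cite[II, \S 3]{900} and \cite[\S 4]{del}. We shall use three standard properties of this extension.
\begin{itemize}
\item[(T1)] $\Hom(N_1,N_2)\otimes\Qb=\Hom_{H_N}(\omega N_1,\omega N_2)$ for $N_1,N_2\in\langle N\rangle$.
\item[(T2)] If $N$ is semi-simple, so is the representation $\omega(N)$; hence $H_N$ is reductive.
\item[(T3)] $\Gal(\Qb/\Q)$ acts on $\langle N\rangle_\Qb$ by semi-linear $\otimes$-equivalences $U\mapsto{}^\sigma U$, compatibly with $\Q$-linear exact $\otimes$-functors. For each $U$, restriction of scalars gives $N'\in\langle N\rangle$ such that $\omega(N')$ is a direct sum of conjugates of $U$, including $U$.
\end{itemize}

\begin{prop}\label{p.conn}
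The group $H_N$ is connected for every $N\in\sB$.
\end{prop}

\begin{proof}
Let $U$ be a faithful representation of $\pi_0(H_N)$, and let $N'=(M',\Lambda')$ be as in (T3). Having a finite Tannakian group is a categorical property \cite[II, 2.20]{900}, so it passes to the conjugates of $U$. Hence $H_{N'}$ is finite. By \eqref{e.PH} so is $P_{M'}$, and the motive underlying any object of $\langle N'\rangle$ is a sum of copies of $\un$.

We thus get a second fibre functor $\omega_0(M,\Lambda)=\Hom_\sM(\un,M)\otimes\Qb$ on $\langle N'\rangle$. The cycle class map is a $\Qpb$-point of the $\Qb$-scheme of $\otimes$-isomorphisms from $\omega_0$ to $\omega$. This scheme is finite, so the point is defined over $\Qb$. This means that $\Lambda'$ is spanned by algebraic classes. Hence $N'$ is a sum of unit objects, and $U$ is trivial.
\end{proof}

Let $A\neq0$ be an abelian variety over $\Qb$ with good reduction. Let $\Mot[A]$ be the category of homological motives obtained from $h^1(A)$ by sums, summands, tensor products and duals. It contains the motives $h(A^n)(r)$. Specialisation and \eqref{e.BO} define a $\otimes$-functor
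\[
\rho:\Mot[A]\to\sB,\qquad M\mapsto(M_\F,H_\dR(M)).
\]
We write $H_A$ for the group of $\rho h^1(A)$.

\begin{lemma}\label{l.red}
Suppose that $\rho$ is full on $\Mot[A]$. Then the conjecture holds for every $X$ with good reduction whose homological motive is isomorphic to an object $M$ of $\Mot[A]$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the class of a cycle of codimension $r$ on $X_\F$, lying in $H^{2r}_\dR(X/\Qb)$. An isomorphism $f:h(X)\to M$ is given by a correspondence, which specialises. So $f(\alpha)$ is a morphism $\un\to\rho M(r)$ in $\sB$. By fullness it is an algebraic class in characteristic $0$, and so is $\alpha=f^{-1}f(\alpha)$.
\end{proof}

\section{The case of degree $1$}\label{s3}

An abelian subvariety $B\subset A$ has good reduction if $A$ has. In this section $B_\F$ denotes the image of its reduction in $A_\F$.

\begin{thm}\label{t.one}
Let $A$ be an abelian variety over $\Qb$ with good reduction, and let $Z\subset A_\F$ be an abelian subvariety. Suppose that $\eta\in H^1_\dR(A/\Qb)$ restricts to $0$ in $H^1_\cris(Z)$. Then there is an abelian subvariety $B\subset A$ such that $\eta|_B=0$ and $Z\subset B_\F$.
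\end{thm}

We need the following special case of Philippon's zero estimate.

\begin{thm}[{\cite[Th. 2.1]{phil}}]\label{t.zero}
Let $G\subset\mathbf{P}^n$ be a connected commutative complex algebraic group of dimension $s$, and let $W$ be a subspace of $\Lie G$. There is a constant $C_0$ with the following property. If a form of degree $D\geq 1$ is not identically zero on $G$ and vanishes at $0$ to order $>sT$ along $W$, then there is a connected algebraic subgroup $G'\ne G$ such that
\[
T^{e}\le C_0D^{s-\dim G'},\qquad e=\dim W/(W\cap\Lie G').
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{t.one}]
Let $B$ be the largest abelian subvariety of $A$ on which $\eta$ vanishes. Then $\eta$ comes from a class on $A/B$, which vanishes on the image of $Z$. We must show that this image is $0$. Replacing $A$ by $A/B$, we may assume that
\begin{equation}\label{e.hyp}
\eta|_{B'}\ne0\quad\text{for every nonzero abelian subvariety }B'\subset A.
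\end{equation}
Put $g=\dim A$, $d=\dim Z$ and $c=g-d$. We suppose that $d\ge1$ and derive a contradiction. The letter $C$ denotes constants independent of the parameters $D,T,U$ below.

\medskip
1) \emph{The group.} The class $\eta$ defines an extension
\[
0\to\G_a\to G\xrightarrow{\ \pi\ }A\to0
\]
together with a hyperplane $W\subset\Lie G$ complementary to $\Lie\G_a$ \cite[I, \S 4]{MM}. The translates of $W$ form an integrable connection on the $\G_a$-torsor $G\to A$, whose class in $H^1_\dR(A)$ is $\eta$.

Let $G'\subset G_\C$ be a connected subgroup with $\Lie G'\subset W_\C$. Then $G'\cap\G_a=0$, so $G'$ is a horizontal section over the abelian subvariety $\pi(G')$, which is defined over $\Qb$. By \eqref{e.hyp},
\begin{equation}\label{e.nosub}
\Lie G'\subset W_\C\ \Longrightarrow\ G'=0 .
\end{equation}

Since $\pi$ is affine, there are an ample line bundle $L$ on $A$ and sections $x_0,\dots,x_n$ of $\pi^*L$ which embed $G$ in $\mathbf{P}^n$. We may assume that $x_0(0)\neq0$. Choose a basis $\partial_1,\dots,\partial_g$ of $W$, viewed as invariant vector fields, and a number field $k$ over which all these data are defined.

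\medskip
2) \emph{A formal model of a closed tube.} Choose a finite extension $K\supset k$ of $\Q_p$, with uniformiser $\varpi$ and residue field $\kappa$, such that $A_K$ extends to an abelian scheme $\sA$ over $\sO_K$ and $Z$ is defined over $\kappa$. Extend $L$ to a line bundle $\sL$ on $\sA$, and let $\sJ\subset\sO_\sA$ be the ideal of $Z$.

Put $K'=K(u)$ with $u^2=\varpi$. Let $\fX$ be the $u$-adic completion of the dilatation of $\sA_{\sO_{K'}}$ along $Z$ \cite[\S 3.2]{BLR}. Explicitly, near a point of $Z$ choose \'etale coordinates $y_1,\dots,y_g$ on $\sA$ such that $\sJ=(\varpi,y_1,\dots,y_c)$. The dilatation adjoins $z_i=y_i/u$ for $i\le c$. It is smooth over $\sO_{K'}$, with \'etale coordinates $z_1,\dots,z_c,y_{c+1},\dots,y_g$. The generic fibre $\fX_{K'}$ is the quasi-compact part of $]Z[$ where $|y_i|\le|u|$ for $i\leq c$.

The globally defined ideal
\[
\sI=u^{-1}\sJ\sO_\fX
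\]
is locally generated by the regular sequence $(u,z_1,\dots,z_c)$. It cuts out a copy of $Z$ in $\fX$, and division by $u$ identifies $\sJ/\sJ^2$ with $\sI/\sI^2$. Now $\sJ/\sJ^2$ is an extension of the conormal bundle of $Z$ in $\sA_\kappa$, which is trivial, by $\sO_Z$. Therefore $\sI^j/\sI^{j+1}=\Sym^j(\sI/\sI^2)$ is a successive extension of $\binom{j+c}{c}$ copies of $\sO_Z$. Since $\dim_\kappa H^0(Z,\sL^D)\le CD^d$, we get for all integers $D,U\ge1$
\begin{equation}\label{e.count}
\log\#H^0(\fX,\sL^D/\sI^U\sL^D)\le CD^dU^{c+1}.
\end{equation}

By hypothesis and \eqref{e.tube}, the torsor with connection $G$ has class $0$ on $]Z[$. It therefore has a horizontal analytic section $\sigma$ over $]Z[$. Adding a constant, we arrange that $\sigma(0)=0$. As $\fX_{K'}$ is quasi-compact, we may multiply all the $x_i$ by one power of $p$ so that
\[
\sigma^*x_i\in H^0(\fX,\sL)\qquad(0\le i\le n).
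\]

\medskip
3) \emph{The auxiliary form.} Let $C_0$ be the constant of Theorem \ref{t.zero}, and fix $C_1>0$ with $C_1^g>C_0$. For $D$ large and a small fixed $\varepsilon>0$, put
\[
T=\lceil C_1D^{1+1/g}\rceil,\qquad U=\lfloor\varepsilon DT^{1/(c+1)}\rfloor .
\]
The assumption $d\ge1$ means that $c+1\le g$. Hence $U\gg D^{1+1/g+1/g^2}$, and
\begin{equation}\label{e.gain}
U/(T\log T)\to\infty\quad\text{as }D\to\infty.
\end{equation}

Since $\dim G=g+1$, there are at least $D^{g+1}/(g+1)!$ monomials of degree $D$ in the $x_i$ which are linearly independent on $G$. They have at least $\exp(TD^{g+1}/(g+1)!)$ linear combinations with integer coefficients in $[0,\exp T]$. On the other hand,
\[
D^dU^{c+1}\le\varepsilon^{c+1}TD^{g+1}.
\]
For $\varepsilon$ small enough, \eqref{e.count} shows that two of these combinations have the same pull-back by $\sigma$ modulo $\sI^U$. Their difference is a form $P$ of degree $D$, not identically zero on $G$, with integer coefficients bounded by $\exp T$, such that
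\begin{equation}\label{e.aux}
P(\sigma^*x_0,\dots,\sigma^*x_n)\in H^0(\fX,\sI^U\sL^D).
\end{equation}

\medskip
4) \emph{Its derivatives vanish.} Put $f=P(x_0,\dots,x_n)/x_0^D$. For a multi-index $\mu$ with $|\mu|\le(g+1)T$, consider the number $\partial^\mu f(0)\in k$.

We first bound it from above. We have $y_i(0)\in\varpi\sO_K$ for $i\le c$, so $|z_i(0)|\le|u|$. Identify $\Lie A$ with $W$, and let $t_1,\dots,t_g$ be the coordinates dual to the $\partial_i$. On a small closed polydisc $|t_i|\le r<1$, independent of $D$, the following hold:
\begin{itemize}
\item $\exp_A$ converges and takes values in $\fX_{K'}$;
\item the generators of $\sI$ have absolute value at most $|u|$;
\item $\sigma^*x_0$, written in a local generator of $\sL$, has a constant absolute value $b>0$.
\end{itemize}
By \eqref{e.aux}, $f\circ\sigma\circ\exp_A$ is bounded by $|u|^Ub^{-D}$ on this polydisc. Since $\sigma$ is horizontal, the partial derivatives of this function at $0$ are the $\partial^\mu f(0)$. Cauchy's inequality gives
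\begin{equation}\label{e.up}
\log|\partial^\mu f(0)|\le U\log|u|+CT .
\end{equation}

We next bound it from below. Take generators of the $k$-algebra of a small affine neighbourhood of $0$ in $G$, including the $x_i/x_0$. Write their derivatives under the $\partial_j$ as polynomials in these generators, and add the coefficients of these polynomials to the list. This gives functions $h_1,\dots,h_l$ such that $\Z[h_1,\dots,h_l]$ is stable under the $\partial_j$. By induction on $|\mu|$, the function $\partial^\mu f$ is a polynomial in the $h_i$ of degree at most $CT$, whose integer coefficients have total absolute value at most $\exp(CT\log T)$. So $\partial^\mu f(0)$ has logarithmic height at most $CT\log T$. If it is nonzero, the product formula gives
\[
\log|\partial^\mu f(0)|\ge-CT\log T .
\]
By \eqref{e.gain} and \eqref{e.up}, it follows that $\partial^\mu f(0)=0$ for all $|\mu|\le(g+1)T$ once $D$ is large.

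\medskip
5) \emph{Conclusion.} Theorem \ref{t.zero} now provides a subgroup $G'\ne G_\C$. Suppose that $\Lie G'$ is not contained in the hyperplane $W_\C$. Then $e=g+1-\dim G'\ge1$, so $T\le CD$, which is false for $D$ large. Hence $G'=0$ by \eqref{e.nosub}. But then $T^g\le C_0D^{g+1}$, contrary to the choice of $C_1$.
\end{proof}

\begin{cor}\label{c.one}
Let $A$ be an abelian variety over $\Qb$ with good reduction, and put $V=H^1_\dR(A/\Qb)$.

a) Every element of $\End^0(A_\F)$ which preserves $V$ comes from $\End^0(A)$.

b) The group $H_A$ is connected and reductive. Its commutant in $\End(V)$ is the image of $\End^0(A)\otimes\Qb$.
\end{cor}

\begin{proof}
Let $(M,\Lambda)$ be a subobject of $\rho h^1(A)$. By Poincar\'e reducibility, $M$ is the kernel of $h^1(A_\F)\to h^1(Z)$ for some abelian subvariety $Z$. Apply Theorem \ref{t.one} to each element of a basis of $\Lambda$, and let $B$ be the identity component of the intersection of the resulting subvarieties. Then $\Lambda$ vanishes on $B$, and $Z\subset B_\F$. These two facts give the two inclusions in
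\[
(M,\Lambda)=\rho h^1(A/B).
\]
So every subobject of $\rho h^1(A)$ is the image of a direct summand of $h^1(A)$. In particular, $\rho h^1(A)$ is semi-simple.

Apply this to the graph of an endomorphism $\phi$ of $\rho h^1(A)$. The graph is the image of a summand $M'$ of $h^1(A)\oplus h^1(A)$. The first projection $M'\to h^1(A)$ is bijective on cohomology, so it is an isomorphism, and $\phi=\rho(\mathrm{pr}_2\circ\mathrm{pr}_1^{-1})$. This proves a). Then b) follows from (T1), (T2) and Proposition \ref{p.conn}.
\end{proof}

\section{The case of complex multiplication}\label{s4}

Let $F\subset\Qb$ be a CM field which is Galois over $\Q$, with group $\Delta$ and complex conjugation $\iota$. For each CM type $\Phi\subset\Delta$, choose an abelian variety $A_\Phi$ over $\Qb$ of type $(F,\Phi)$. It has good reduction \cite{ST}. Put $J=\prod_\Phi A_\Phi$.

By Theorem \ref{t.hodge} a), $\Mot[J]$ is equivalent to the category of rational representations of the Mumford--Tate torus of $J$. Let $T$ be the extension of this torus to $\Qb$. It is also the Tannakian group of $H_\dR$ on $\Mot[J]$, so that $H_J\subset T$.

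We recall the description of $X^*(T)$ \cite[I, 3.7]{900}. A character $\chi$ is determined by the function which sends $\tau\in\Delta$ to the first Hodge index of the conjugate character $\tau\chi$. This identifies $X^*(T)$ with a lattice of functions $\Delta\to\Z$, on which the Galois group acts by right translations. The weight of $\chi$ is the constant $\chi(\tau)+\chi(\iota\tau)$. Let $L_\Phi\subset H^1_\dR(A_\Phi)$ be the line on which $F$ acts through its inclusion in $\Qb$. Then $T$ acts on $L_\Phi$ by the characteristic function $1_\Phi$.

Let $R\subset X^*(T)$ be the group of characters which are trivial on $H_J$.

\begin{prop}\label{p.R}
The space $R\otimes\Q$ is stable under right translations, and contains no nonzero function with values in $\{0,1,-1\}$.
\end{prop}

\begin{proof}
Let $L_\chi$ be the object of rank one of $\Mot[J]_\Qb$ attached to $\chi$. Then $\chi\in R$ if and only if $\rho(L_\chi)\simeq\un$. We have ${}^\sigma L_\chi\simeq L_{\sigma\chi}$, so the first claim follows from (T3). Since specialisation preserves weights, the elements of $R$ have weight $0$.

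Let $\psi\in R\otimes\Q$ take its values in $\{0,1,-1\}$. By the last remark, $\psi(\iota\tau)=-\psi(\tau)$. Choose a set $\Psi$ of representatives for the action of $\iota$ on the zero set of $\psi$. Then
\[
\Phi=\Psi\cup\psi^{-1}(1),\qquad\Phi'=\Psi\cup\psi^{-1}(-1)
\]
are CM types, and $\psi=1_\Phi-1_{\Phi'}$ is a character of $T$. A nonzero multiple of $\psi$ is trivial on $H_J$. As $H_J$ is connected, so is $\psi$ itself.

Thus $L_\Phi$ and $L_{\Phi'}$ are isomorphic as representations of $H_J$. Extend an isomorphism between them by $0$ on the other eigenlines of the $H^1_\dR(A_{\Phi''})$. We get an endomorphism of $H^1_\dR(J)$ which commutes with $H_J$. By Corollary \ref{c.one} b), it comes from $\End^0(J)\otimes\Qb$, so it commutes with $T$. Hence $1_\Phi=1_{\Phi'}$, and $\psi=0$.
\end{proof}

\begin{lemma}\label{l.small}
Let $\Delta$ be a finite abelian group. Every nonzero translation-stable $\Q$-vector space $I$ of functions $\Delta\to\Q$ contains a nonzero function with values in $\{0,1,-1\}$.
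\end{lemma}

\begin{proof}
The space $I\otimes\Qb$ contains a character $\lambda$ of $\Delta$, and all its Galois conjugates. These conjugates are the faithful characters of the cyclic group $\Delta/\ker\lambda$. Let $x$ be a generator of this group and $n$ its order. In its group ring, write
\[
\prod_{\ell\mid n}\big(1-x^{n/\ell}\big)=\sum_y\psi(y)\,y ,
\]
where $\ell$ runs through the prime divisors of $n$. The elements $x^{n/\ell}$ have distinct prime orders, so the terms in the expansion of the product are pairwise distinct. Hence $\psi$ is nonzero, with values in $\{0,1,-1\}$.

A character which is not faithful is trivial on some $x^{n/\ell}$, so it annihilates the product. By Fourier inversion, $\psi$ is a linear combination of faithful characters. Its pull-back to $\Delta$ is therefore a $\Q$-valued element of $I\otimes\Qb$, that is, an element of $I$.
\end{proof}

Proposition \ref{p.R} and Lemma \ref{l.small} show that $R=0$ when $\Delta$ is abelian. In other words:

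\begin{thm}\label{t.cm}
If $F$ is abelian over $\Q$, then $H_J=T$.\qed
\end{thm}

\begin{rque}\label{r.simple}
Proposition \ref{p.R} also applies to some non-abelian fields. Let $A$ be a CM abelian variety whose Hodge group is a $\Q$-simple torus, for example a simple CM surface. Its rational characters of weight $0$ form an irreducible Galois module, which contains a function $1_\Phi-1_{\iota\Phi}$. This module therefore meets $R$ trivially. So $H_A$ is the Mumford--Tate torus of $A$, and the conjecture holds for all powers of $A$.

On the other hand, Lemma \ref{l.small} fails as soon as $\Q[\Delta]$ has infinitely many minimal left ideals. This is why the method does not reach all CM abelian varieties.
\end{rque}

\section{Proof of Theorem \ref{t1}}\label{s5}

\begin{thm}\label{t.full}
If $A$ is admissible, then $\rho$ is full on $\Mot[A]$.
\end{thm}

\begin{proof}
Choose an abelian CM field $F$ containing the endomorphism fields of the simple factors of type (CM), and let $J$ be as in \S\ref{s4}. Each of these factors is isogenous to a factor of $J$. We may therefore assume that $A=B\times J$, where $B$ is a product of pairwise non-isogenous simple varieties of types (RM), (QM) and (S). Put $H=H_A$, $V_B=H^1_\dR(B)$ and $V_J=H^1_\dR(J)$. Let $\nu$ be the character by which $H$ acts on $\Qb(-1)=H_\dR(\un(-1))$.

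The algebra $\End^0(B)\otimes\Qb$ is a product of matrix algebras $M_{m_j}(\Qb)$ with $m_j\in\{1,2\}$. Accordingly,
\[
V_B=\bigoplus_jU_j^{\oplus m_j},
\]
where $\dim U_j=2$ for types (RM) and (QM), and $\dim U_j=4$ for type (S). A polarisation induces on each $U_j$ a symplectic form with values in $\Qb(-1)$ \cite[\S 2]{milne1}, and $H$ acts on $U_j$ by similitudes with multiplier $\nu$. By Corollary \ref{c.one} b), the $U_j$ are irreducible and pairwise non-isomorphic representations of $H$. Put $S=\prod_j\Sp(U_j)$, acting trivially on $V_J$. Since $H_J$ is commutative, $H^\der\subset S$.

\medskip
1) \emph{The group $H^\der$ maps onto each $\Sp(U_j)$.} We have $H=Z^0H^\der$, where $Z^0$ is the connected centre of $H$. As $Z^0$ acts on $U_j$ by a character $\zeta_j$, the image of $H^\der$ in $\Sp(U_j)$ is connected, semi-simple and irreducible. This settles the case $\dim U_j=2$.

If $\dim U_j=4$, the only proper subgroup with these properties is $\SL_2$ acting through $\Sym^3$. In that case the eigenvalues of any element of $H(\Qpb)$ on $U_j$ would have the form $\lambda a^3,\lambda a,\lambda a^{-1},\lambda a^{-3}$. By \eqref{e.PH} this would apply to a power of Frobenius, so the slopes would be in arithmetic progression. But the slopes of a non-supersingular abelian surface are $(0,0,1,1)$ or $(0,\frac12,\frac12,1)$.

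\medskip
2) \emph{We have $H^\der=S$.} For each $j$, exactly one simple ideal $\mathfrak h_j$ of $\Lie H^\der$ acts nontrivially on $U_j$, and it maps isomorphically onto $\mathfrak{sp}(U_j)$. It suffices to show that these ideals are distinct.

Suppose that $\mathfrak h_i=\mathfrak h_j$. Each of $\mathfrak{sl}_2$ and $\mathfrak{sp}_4$ has only one nontrivial representation of minimal dimension, so $U_i\simeq U_j$ as representations of $H^\der$. Moreover $\zeta_i^2=\nu=\zeta_j^2$ on the torus $Z^0$, so $\zeta_i=\zeta_j$. Hence $U_i\simeq U_j$ as representations of $H$, and $i=j$.

\medskip
3) \emph{Invariants.} Every object of $\Mot[A]$ is a summand of a sum of motives
\[
M=h^1(B)^{\otimes a}\otimes h^1(J)^{\otimes b}(r).
\]
By duality and (T1), it suffices to show that $H_\dR(M)^H$ is spanned over $\Qb$ by algebraic classes in characteristic $0$. By 2), this space is $0$ if $a$ is odd. If $a=2a'$, it is contained in
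\[
\big(V_B^{\otimes2a'}(a')\big)^S\otimes V_J^{\otimes b}(r-a').
\]
The first factor is spanned by products of divisor classes \cite[Th. 3.2]{milne1}; in particular $H$ acts trivially on it. On the second factor $H$ acts through its quotient $H_J$, which equals $T$ by Theorem \ref{t.cm}. The invariants of $T$ are spanned by algebraic classes by Theorem \ref{t.hodge} a). This concludes the proof.
\end{proof}

A product of admissible abelian varieties is admissible. By Lemma \ref{l.red} and Theorem \ref{t.full}, it remains to check that the motive of each kind of factor in Theorem \ref{t1} lies in $\Mot[A]$ for some admissible $A$.

\subsection{Elliptic curves}
An elliptic curve is of type (CM) or (RM).

\subsection{Modular curves}
The motive of a curve is generated by that of its Jacobian and by Tate motives, and the Jacobian has good reduction if the curve has. Over $\Qb$, a simple factor of the Jacobian of a modular curve is a CM elliptic curve \cite{shimura}, or else is of type (RM) or (QM) \cite{ribet2,pyle}.

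\subsection{Fermat hypersurfaces}
Let $X^n_m$ be the Fermat hypersurface of degree $m$ and dimension $n$. For $n\ge2$, it is dominated by the blow-up of $X^{n-1}_m\times X^1_m$ along $X^{n-2}_m\times X^0_m$ \cite[\S 1]{SK}. By induction, its motive is generated by $h^1(X^1_m)$ and Tate motives. The group $\mu_m\times\mu_m$ acts on $H^1(X^1_m)$ without multiplicities. So the simple factors of the Jacobian of $X^1_m$ have complex multiplication by subfields of $\Q(\mu_m)$, and are of type (CM).

This completes the proof of Theorem \ref{t1}.\qed

\begin{rque}\label{r.ell}
For a product of elliptic curves, \cite{openai} can be avoided as follows. Take for $\sM$ the category generated by elliptic curves, and for $J$ a product of pairwise non-isogenous CM elliptic curves $E_i$. The required cases of Theorem \ref{t.hodge} are then due to Imai \cite{imai} and Spie\ss\ \cite{spiess}. The rational characters of $T$ of weight $0$ form a direct sum of pairwise non-isomorphic Galois modules $\Q\epsilon_i$, where $\epsilon_i$ is the quadratic character of $\End^0(E_i)$. If $R\ne0$, then $R\otimes\Q$ contains some $\epsilon_i$. But $\epsilon_i$ is the difference of the characters of the two eigenlines of $H^1_\dR(E_i)$, and the proof of Proposition \ref{p.R} excludes this.
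\end{rque}

\section{Proof of Corollary \ref{c2}}\label{s6}

Let $X$ be the Fermat curve $x^m+y^m=1$, and let $T$ be the torus of \S\ref{s4} for $F=\Q(\mu_m)$, so that $\Delta=(\Z/m)^\times$. The space $H^1_\dR(X/\Q)$ has a basis of eigenvectors $\eta_{a,b}$ for $\mu_m\times\mu_m$, indexed by the pairs $a,b\in\Z/m$ such that $a$, $b$ and $a+b$ are nonzero. The class $\eta_{a,b}$ is holomorphic exactly when $\langle a/m\rangle+\langle b/m\rangle<1$. So $T$ acts on it by the character
\[
\chi_{a,b}(t)=1-\langle ta/m\rangle-\langle tb/m\rangle+\langle t(a+b)/m\rangle .
\]
Let $\phi$ be the Frobenius endomorphism of $X$ modulo $p$. By \cite[Th. 1.7]{coleman} (see also \cite[\S 5]{kashio}),
\begin{equation}\label{e.col}
\phi^*\eta_{a,b}\in\Q^\times\cdot\frac{\Gamma_p(\langle p(a+b)/m\rangle)}{\Gamma_p(\langle pa/m\rangle)\,\Gamma_p(\langle pb/m\rangle)}\;\eta_{pa,pb}.
\end{equation}

Consider the formal sum $\sum n_a[a]$. Both conditions of Corollary \ref{c2} are unchanged if we multiply it by a positive integer. They are also unchanged if we add a multiple of $[a]+[-a]$, because $\Gamma_p(z)\Gamma_p(1-z)=\pm1$.

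Now the elements $[a]+[-a]$ and $[a]+[b]-[a+b]$ span the $\Q$-vector space of all formal sums. Indeed, in the quotient by their span, $a\mapsto[a]$ (with $[0]=0$) is a homomorphism from a finite group, hence zero. Replacing $(a,b)$ by $(-a,-b)$ to change signs, we may therefore assume that
\[
\sum_an_a[a]=\sum_{i=1}^r\big([a_i]+[b_i]-[a_i+b_i]\big).
\]

For $s\in\Delta$, put $v_s=\bigotimes_i\eta_{sa_i,sb_i}$. These vectors span the de Rham realisation of a summand $M$ of $h^1(X)^{\otimes r}$, cut out by an idempotent of $\Q[(\mu_m\times\mu_m)^r]$. The torus $T$ acts on $v_s$ by the character $t\mapsto\frac r2-w(ts)$. By \eqref{e.col}, $\phi$ induces an endomorphism of $M_\F$, and
\[
\phi^*v_s=c(s)\,v_{ps},\qquad c(s)\in\Q^\times\cdot\gamma(ps)^{-1}.
\]

Suppose that all the $\gamma(s)$ are algebraic. Then $\phi^*$ is an endomorphism of $\rho M$. By Theorem \ref{t.full} it comes from an endomorphism of $M$, so it commutes with $T$. Hence $v_1$ and $v_p$ have the same character, that is, $w(pt)=w(t)$ for all $t$.

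Conversely, suppose that this identity holds. Then the linear automorphism $\theta:v_s\mapsto v_{ps}$ commutes with $T$, so it belongs to $\End(M)\otimes\Qb$. Thus $\theta^{-1}\phi^*$ lies in the finite-dimensional $\Qb$-algebra $\End(M_\F)\otimes\Qb$, and its eigenvalues $c(s)$ are algebraic.\qed

\begin{rque}\label{r.ram}
Take $m=p=3$. Over $\Qb$ the Fermat cubic has good supersingular reduction, and $p$ ramifies in its CM field. An element of degree $1$ of the Weil group which acts nontrivially on $\mu_3$ gives an endomorphism of the reduction. By Coleman's formula in the form of \cite[\S 5]{kashio}, its matrix in the basis $\eta_{1,1},\eta_{2,2}$ is antidiagonal, and its entries are algebraic multiples of $(\Gamma_3(\frac13)/\Gamma_3(\frac23))^{\pm3}$. This endomorphism does not preserve the Hodge filtration, so it does not lift. By Corollary \ref{c.one} a), the quotient $\Gamma_3(\frac13)/\Gamma_3(\frac23)$ is transcendental.

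Here $\Gamma_3$ is the extension of Morita's function to $\Q_3$ which satisfies the duplication formula \cite[\S 4]{kashio}. It should not be confused with Coleman's extension, which is normalised to take the value $1$ at $\frac13$ and $\frac23$.
\end{rque}

\end{document}
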